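\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theo]{Question}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Curr}{\mathrm{Curr}}
\newcommand{\cvb}{\overline{cv}}
\newcommand{\CVb}{\overline{CV}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Currents dual to trees, and growth under cocycles of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
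\maketitle

\begin{abstract}
We prove an Oseledets theorem for integrable ergodic cocycles with values in $\Out(F_N)$. This answers a question of Horbez, who treated independent increments. Almost surely, every conjugacy class of $F_N$ has an exponential growth rate, determined by an equivariant filtration by subgroups, and at most $\frac{3N-2}{4}$ of these rates are positive. We then show that almost surely, all geodesic currents have a growth rate, taken from a deterministic set of fewer than $7N$ numbers. The geometric input is that a tree with trivial arc stabilizers is dual to at most $3N-3$ ergodic currents besides those carried by its point stabilizers.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Under iteration of an outer automorphism of the free group $F_N$, every conjugacy class has an exponential growth rate. By a theorem of Levitt and Lustig, at most $\frac{3N-2}{4}$ of these rates are positive \cite{Lev09}. Such rates play the role of eigenvalues. For matrices, Oseledets' theorem \cite{Ose68} extends the theory of eigenvalues from the powers of one matrix to the products of a stationary sequence. We aim at the corresponding extension for $\Out(F_N)$.

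Building on Karlsson's work on mapping classes \cite{Kar14}, Horbez treated products of \emph{independent} automorphisms. He obtained a deterministic filtration of $F_N$ with at most $\frac{3N-2}{4}$ positive exponents \cite[Theorem 0.3]{Hor16}, in analogy with a theorem of Furstenberg--Kifer \cite{FK83} and Hennion \cite{Hen84}. For stationary sequences, he showed that the elements which are hyperbolic in a certain random tree grow at the maximal rate \cite[Theorem 5.1]{Hor16}. The other elements only receive an upper bound, and he asked for a full Oseledets theorem in this setting. The general theorems of Karlsson--Ledrappier \cite{KaL06} and Gou\"ezel--Karlsson \cite{GK20} also concern the top exponent.

Let $\theta$ be an ergodic measure-preserving transformation of a standard probability space $(\Omega,\PP)$, not necessarily invertible. Let $\phi:\Omega\to\Out(F_N)$ be measurable, where $N\ge2$, and let
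$$\Phi_n(\omega):=\phi(\theta^{n-1}\omega)\cdots\phi(\omega).$$
We write $\|g\|$ for the cyclically reduced length of $g$. The cocycle is \emph{integrable} if the function $\log\sup_{g\neq 1}\|\phi(\omega)g\|/\|g\|$ is integrable. A \emph{subgroup system} is a finite, possibly empty, set of conjugacy classes of nontrivial finitely generated malnormal subgroups, such that subgroups from different classes intersect trivially.

\begin{theo}\label{intro-classes}
Let $\Phi_n$ be an integrable ergodic cocycle in $\Out(F_N)$. There exist (deterministic) numbers $\lambda_1>\dots>\lambda_p>\lambda_{p+1}=0$, with $p\le\frac{3N-2}{4}$, and measurable families of subgroup systems
$$\{[F_N]\}=\HH_1(\omega),\ \HH_2(\omega),\ \dots,\ \HH_{p+1}(\omega),\ \HH_{p+2}(\omega)=\emptyset,$$
such that the following hold for almost every $\omega$.
\begin{enumerate}
\item Every member of $\HH_{i+1}(\omega)$ is conjugate into a member of $\HH_i(\omega)$, and we have $\phi(\omega)\HH_i(\omega)=\HH_i(\theta\omega)$.
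\item If $g\neq 1$ is conjugate into a member of $\HH_i(\omega)$, but into no member of $\HH_{i+1}(\omega)$, then
$$\lim_{n\to+\infty}\frac1n\log\|\Phi_n(\omega)g\|=\lambda_i.$$
\end{enumerate}
\end{theo}

The bound on $p$ is attained by constant cocycles \cite[Example 5.26]{Hor16}. When the increments are independent, the systems $\HH_i$ are deterministic, and we recover Horbez's filtration (Corollary \ref{iid}).

Conjugacy classes are only the analogue of integer vectors. There are countably many of them, and they are never contracted. The analogue of the whole vector space is the infinite-dimensional cone of geodesic currents, to which the length $\|\cdot\|$ extends linearly and continuously. Our second theorem deals with all currents at once. A current is \emph{carried} by a subgroup system if it is concentrated on lines whose two ends lie in the boundary of one subgroup of the system.

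\begin{theo}\label{intro-currents}
In the setting of Theorem \ref{intro-classes}, there is a (deterministic) set $\Lambda\subseteq\mathbb{R}$ with fewer than $7N$ elements, such that the following hold for almost every $\omega$.
\begin{enumerate}
\item For every nonzero current $\eta$, the limit
$$\lambda(\omega,\eta):=\lim_{n\to+\infty}\frac1n\log\|\Phi_n(\omega)\eta\|$$
exists and belongs to $\Lambda$.
\item Call an ergodic current $\eta$ \emph{exceptional} if $\lambda(\omega,\eta)\neq\lambda_i$, where $i$ is the largest index such that $\HH_i(\omega)$ carries $\eta$. Up to scaling, there are finitely many exceptional currents. At most $3N-3$ of them have a positive exponent, and at most $3N-3$ have a negative exponent.
\item For all $t\in\mathbb{R}$, the cone $\mathcal{C}_t(\omega):=\{0\}\cup\{\eta\,|\,\lambda(\omega,\eta)\le t\}$ is closed. It is generated by the exceptional currents it contains, together with the currents carried by the systems $\HH_i(\omega)$ with $\lambda_i\le t$.
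\end{enumerate}
\end{theo}

The cones $\mathcal{C}_t(\omega)$ form the Oseledets filtration of the space of currents. In particular, the exponentially contracted currents form a simplicial cone of dimension at most $3N-3$. The repelling current of a fully irreducible automorphism is an example of an exceptional current. To our knowledge, Theorem \ref{intro-currents} is new even for independent increments. For a single automorphism, the dynamics on currents were described by Lustig--Uyanik \cite{LU19} in the atoroidal case, and by Guerch \cite{Gue22} on a relative space of currents. We do not claim that the bound $7N$ is optimal, see Question \ref{sign}.

Theorem \ref{intro-currents} relies on the following statement, in which no cocycle appears.

\begin{theo}\label{intro-dual}
Let $T$ be a tree in the closure of outer space, with trivial arc stabilizers. Up to scaling, there are at most $3N-3$ ergodic currents that are dual to $T$ and are not carried by a point stabilizer. Every current dual to $T$ is a sum of multiples of these and of currents carried by point stabilizers.
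\end{theo}

For \emph{free} actions with dense orbits, Coulbois and Hilion obtained the better bound $3N-5$ \cite{CH16}. Namazi, Pettet and Reynolds proved related results for laminations of unfolding sequences \cite{NPR14}. We need trees with arbitrary point stabilizers, since these appear whenever conjugacy classes have several growth rates. We show that a dual current giving no mass to point stabilizers crosses some free splittings arbitrarily rarely. We then show that such a current is built from boundedly many long words. The last step is a variation on the classical method of bounding the number of ergodic measures by a number of towers, used for free groups in \cite{CH16,NPR14,BHL20}.

The induction on point stabilizers in the proof of Theorems \ref{intro-classes} and \ref{intro-currents} comes from \cite{Lev09,Hor16}, and the bound on $p$ uses Horbez's count of chains of actions. In \cite{Hor16}, independence forces the point stabilizers to have finite orbits, which allows passing to a first return measure. This fails for general cocycles. We instead make the tree equivariant over an extension of $\Omega$, using the skew product of Karlsson and Ledrappier. We also let the basepoint in outer space move with $\omega$, which gives a class of cocycles that is stable under restriction to random subgroups.

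\medskip

The paper is organised as follows. Section \ref{sec-background} collects facts about trees and currents. Theorem \ref{intro-dual} is proved in Section \ref{sec-dual}. In Section \ref{sec-growth}, we prove Theorems \ref{intro-classes} and \ref{intro-currents}, and derive consequences for random walks, for cocycles in $\Aut(F_N)$, and for the backward horoboundary of outer space.

\section{Background on trees and currents}\label{sec-background}

\subsection{Outer space}

Let $F$ be a free group of rank $N$, and let $b$ be its Cayley tree in a fixed basis. We assume $N\ge2$, except in inductive statements. We denote by $cv(F)$ the unprojectivized outer space. Its closure $\cvb(F)$ consists of the nontrivial minimal very small $F$-trees, and has compact projectivization $\CVb(F)$. When $N=1$, all these trees are lines. The group $\Out(F)$ acts on the right, by $\|g\|_{T\Phi}=\|\Phi g\|_T$. For $S\in cv(F)$ and $T\in\cvb(F)$, we let $\vol(S)$ be the volume of $S/F$, and
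$$\Lip(S,T):=\sup_{g\neq1}\frac{\|g\|_T}{\|g\|_S}.$$
This is the infimal Lipschitz constant of an equivariant map $S\to T$. The supremum is achieved on a finite set depending only on $S$, so it is continuous in $T$ (see \cite[Section 1.4]{Hor16}). If $T\in cv(F)$, then $\Lip(S,T)\ge\vol(T)/\vol(S)$. By the quasi-symmetry of the Lipschitz metric on the thick part \cite{AKB12}, there is a constant $C$ such that
\begin{equation}\label{sym}
\log\Lip(b\Phi,b)\le C\log\Lip(b,b\Phi)+C\qquad\text{for all }\Phi\in\Out(F).
\end{equation}

A \emph{free splitting} is a nontrivial minimal simplicial $F$-tree with trivial edge stabilizers and edges of length $1$. Let $B_1,\dots,B_q$ represent the conjugacy classes of its nontrivial vertex groups. If all other vertices have valence at least $3$, then the number $k$ of orbits of edges satisfies
\begin{equation}\label{euler}
k\le 3N-3-\sum_{j=1}^q(3\,\rk B_j-2).
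\end{equation}
Indeed, if there are $q_0$ other orbits of vertices, then $N-1=k-q_0-q+\sum_j\rk B_j$ and $2k\ge 3q_0+q$.

\subsection{Trees with trivial arc stabilizers}

Trees in $\cvb(F)$ with dense orbits have trivial arc stabilizers \cite[Lemma 4.2]{LL03}. If $T\in\cvb(F)$ has trivial arc stabilizers, then its nontrivial point stabilizers form a subgroup system, and have rank less than $N$ \cite[Theorem III.2]{GL95}. We set
$$v(T):=\inf_{S\in cv(F)}\vol(S)\,\Lip(S,T).$$
The function $v$ is upper semicontinuous on $\cvb(F)$, being an infimum of continuous functions. It vanishes exactly on the trees with dense orbits \cite[Theorem 3.13]{Hor16}. A \emph{morphism} is an equivariant map such that every segment is a finite union of isometrically embedded subsegments. The following lemma is standard.

\begin{lemma}\label{volume}
Let $U\in\cvb(F)$.
\begin{enumerate}
\item If $f:U\to T$ is a morphism to a tree $T\in\cvb(F)$, then for all $u,u'\in U$, the set $f([u,u'])$ lies in the closed $v(U)$-neighborhood of $[f(u),f(u')]$.
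\item If $U$ has trivial arc stabilizers and $v(U)>0$, then $U$ contains an open arc of length at least $v(U)/(3N-3)$ which contains no branch point and is disjoint from its other translates. Collapsing the complement of its orbit gives a Lipschitz map from $U$ to a one-edge free splitting.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $S\in cv(F)$ with $\vol(S)$ close to $v(U)$, and an equivariant $1$-Lipschitz map $h:S\to U$ that is linear on edges. It is onto by minimality. If $h(s)=u$ and $h(s')=u'$, then $[u,u']\subseteq h([s,s'])$. By bounded cancellation \cite[Lemma 3.1]{BFH97}, the set $fh([s,s'])$ lies within $\vol(S)$ of $[f(u),f(u')]$. This proves the first assertion.

By \cite{Lev94}, the tree $U$ is a graph of actions whose edges have positive length, and whose vertex actions have dense orbits or are points. By \eqref{euler}, we may assume that there are at most $3N-3$ orbits of edges. Each vertex tree receives a $1$-Lipschitz map with dense image from a free simplicial tree of arbitrarily small covolume. Reattaching the edges to these trees, after lengthening them slightly, shows that $v(U)$ is at most the total length of the orbits of edges. The interior of a longest edge is the required arc.
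\end{proof}

\subsection{Geodesic currents}\label{sec-currents}

We refer to \cite{Kap06} for details. Let $\partial^2F$ be the space of \emph{lines}, i.e. of unordered pairs of distinct points of $\partial F$. A \emph{current} is an $F$-invariant Radon measure on $\partial^2F$. Every $g\neq1$ defines a counting current $\eta_g$, and the multiples of these are dense in the space $\Curr(F)$ of currents. A nonzero current is \emph{ergodic} if it spans an extremal ray, and every current is an integral of ergodic ones.

For a nonempty reduced word $w$, let $\eta(w)$ be the mass of the lines of $b$ containing a given path labelled $w$. This identifies currents with the nonnegative functions satisfying $\eta(w)=\eta(w^{-1})=\sum_a\eta(wa)$, where $a$ runs over the letters for which $wa$ is reduced.

Kapovich and Lustig \cite{KL09} constructed a continuous pairing $\cvb(F)\times\Curr(F)\to\mathbb{R}_+$, linear in the current, with $\pair{T}{\eta_g}=\|g\|_T$ and $\pair{T\Phi}{\eta}=\pair{T}{\Phi\eta}$. We set $\|\eta\|:=\pair b\eta$. The set $\{\|\eta\|\le1\}$ is compact. By density of counting currents, we have
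\begin{equation}\label{lip}
\pair T\eta\le\Lip(S,T)\pair S\eta .
\end{equation}
We say that $\eta$ is \emph{dual} to $T$ if $\pair T\eta=0$.

Let $H\subseteq F$ be finitely generated and malnormal. The distinct translates of $\partial^2H$ are disjoint, and their union is closed. A current concentrated on this union is \emph{carried} by $H$. Restriction identifies these currents with $\Curr(H)$, and respects ergodicity. Under this identification, pairing with $T$ becomes pairing with the $H$-minimal subtree of $T$, and is zero if $H$ is elliptic. An ergodic current is either carried by $H$, or gives no mass to $\partial^2H$.

Assume now that $T\in\cvb(F)$ has dense orbits, and let $\widehat T$ be the union of its metric completion $\overline T$ and its boundary. The \emph{observers' topology} on $\widehat T$ is generated by the components of complements of points. There is an equivariant map $Q:\partial F\to\widehat T$ such that $g_ko\to Q(\xi)$ in this topology, for all $o\in T$ and all sequences $g_k\to\xi$. The lines whose two ends have the same image form a closed set $L(T)$, on which $Q$ induces a continuous map to $\overline T$. See \cite{LL03,CHL07,CHL08}, or the summary in \cite[Section 2.1]{CH16}.

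\begin{theo}[Kapovich--Lustig \cite{KL10}]\label{KL}
A current is dual to $T$ if and only if its support is contained in $L(T)$.
\end{theo}

\section{Currents dual to a tree}\label{sec-dual}

The proof of Theorem \ref{intro-dual} goes through the following notion.

\begin{de}
A current $\eta$ on $F$ is \emph{thin} if $F$ is not cyclic and $\inf_Z\pair Z\eta=0$, where $Z$ runs over the one-edge free splittings of $F$.
\end{de}

\subsection{Ergodic components of thin currents}

\begin{lemma}\label{towers}
Let $\eta_1,\dots,\eta_m$ be pairwise nonproportional ergodic currents whose sum $\eta$ is thin. Then there is a free splitting, with nontrivial vertex groups $B_1,\dots,B_q$ up to conjugacy, such that at most $3N-3-\sum_j(3\,\rk B_j-2)$ of the $\eta_i$ are carried by none of the $B_j$.
\end{lemma}

\begin{proof}
\textit{Step 1: graphs over the rose.} Let $R:=b/F$. A \emph{graph over $R$} is a finite graph $G$ without vertices of valence one, with a homotopy equivalence $G\to R$ sending edges to edges. Its oriented edges are thus labelled by letters. We write $|G|$ for its number of edges. A \emph{turn} is a reduced path of length two, and it is \emph{illegal} if its label is not reduced.

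Let $\nu$ be a current. For a reduced path $\gamma$ in $G$, let $\nu_G(\gamma)$ be the mass of the lines of $\widetilde G$ containing a given lift of $\gamma$. We use three quantities:
\begin{itemize}
\item the sum $\iota_G(\nu)$ of $\nu_G(\gamma)$ over the unoriented illegal turns $\gamma$;
\item the defect $\delta_G(\nu):=\pair{\widetilde G}{\nu}-\|\nu\|\ge0$;
\item for a reduced word $w$, the sum $\nu_G[w]$ of $\nu_G(\gamma)$ over the paths $\gamma$ labelled $w$.
\end{itemize}
These are continuous and linear in $\nu$, so linear inequalities between them need only be checked on loops.

If $G\neq R$, then $G$ has an illegal turn. Fold it, and delete the folded edge if it has become terminal. We get a graph $G'$ over $R$ with $|G|-2\le|G'|<|G|$. A reduced loop is shortened by twice the number of times it takes the folded turn, and its number of illegal turns does not increase. Hence $\iota_{G'}\le\iota_G$ and $\delta_G\le\delta_{G'}+2\iota_G$. Iterating, we get
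\begin{equation}\label{defect}
\delta_G(\nu)\le 2|G|\,\iota_G(\nu).
\end{equation}
Cancelling a pair of inverse letters in a cyclic word changes the number of occurrences of $w^{\pm1}$ by at most $2|w|$. Therefore
\begin{equation}\label{words}
\big|\nu_G[w]-\nu(w)\big|\le |w|\,\delta_G(\nu).
\end{equation}

\textit{Step 2: large graphs with small defect.} Choose one-edge free splittings $Z_n$ such that $\epsilon_n:=\pair{Z_n}{\eta}$ tends to $0$. Take the Stallings core graphs of the vertex groups of $Z_n$, which immerse in $R$. Attach an arc labelled by a nonempty reduced word, so as to get a graph $G'_n$ over $R$ in which this arc is dual to $Z_n$. Illegal turns only occur at the ends of the arc, so $\iota_{G_n'}(\eta)\le2\epsilon_n$.

If some $\epsilon_n$ vanishes, then almost every line avoids the arc. All the $\eta_i$ are then carried by vertex groups of $Z_n$, and we are done. Otherwise $|G'_n|\to\infty$, because graphs of bounded size account for only finitely many splittings. Fold $G'_n$ until it first has at most $\epsilon_n^{-1/2}$ edges, which is possible for $n$ large, and call the result $G_n$. Then $|G_n|\to\infty$, and by \eqref{defect} we have
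$$\iota_{G_n}(\eta)\le2\epsilon_n,\qquad\delta_{G_n}(\eta)\le4\epsilon_n^{1/2}.$$
The same bounds hold for each $\eta_i$. By \eqref{words}, we have $(\eta_i)_{G_n}[w]\to\eta_i(w)$ for all $w$.

\medskip
\textit{Step 3: long edges.} A \emph{natural edge} of $G_n$ is a maximal path whose interior vertices have valence two. Pass to a subsequence on which the $G_n$ are homeomorphic, and each natural edge is either \emph{short} (its label is constant) or \emph{long} (its length tends to infinity). There is at least one long edge. The short edges and the vertices of valence at least three form a labelled graph $\Gamma$ that does not depend on $n$. Collapsing the components of $\Gamma$ yields a free splitting whose vertex groups $B_j$ are their fundamental groups. By \eqref{euler}, it is enough to bound the number of $\eta_i$ carried by no $B_j$ by the number of long edges.

Let $E$ be a long edge, of length $|E|_n$ in $G_n$. After a further extraction, the limit
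$$c_{i,E}:=\lim_{n\to+\infty}|E|_n\,(\eta_i)_{G_n}(E)$$
exists. It is finite because $\pair{\widetilde G_n}{\eta_i}$ is bounded. We may also assume that for every reduced word $w$, the number of occurrences of $w^{\pm1}$ in the label of $E$, divided by $|E|_n$, has a limit $\mu_E(w)$. The paths of length $|w|$ that overlap $E$ without being contained in it have total weight $O\big((\eta_i)_{G_n}(E)\big)$, which tends to $0$. Thus
\begin{equation}\label{decomp}
\eta_i(w)=\sum_Ec_{i,E}\,\mu_E(w)+\lim_{n\to+\infty}\ \sum_{\gamma\subseteq\Gamma\text{ labelled }w}(\eta_i)_{G_n}(\gamma).
\end{equation}

Assume that $c_{i,E}>0$. As $\iota_{G_n}(\eta_i)\to0$, the illegal turns inside $E$ have frequency tending to $0$. So $\mu_E$ satisfies the relations of Section \ref{sec-currents}, and is a nonzero current. By \eqref{decomp}, the difference $\eta_i-c_{i,E}\mu_E$ is also a current. Ergodicity implies that $\eta_i$ is proportional to $\mu_E$. Each long edge therefore has $c_{i,E}>0$ for at most one $i$.

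Finally, assume that $c_{i,E}=0$ for all $E$. By \eqref{decomp}, every word $w$ with $\eta_i(w)>0$ labels a path in $\Gamma$. By compactness, every line in the support of $\eta_i$ is read along a bi-infinite path in $\Gamma$. Hence $\eta_i$ is carried by some $B_j$.
\end{proof}

\begin{prop}\label{hereditary}
Let $\mathcal{E}$ be a finite set of pairwise nonproportional ergodic currents on a free group $F$ of rank $N\ge1$. Assume that for every free factor $B$ (including $F$) which carries a member of $\mathcal{E}$, the sum of the members carried by $B$ is thin as a current on $B$. Then $|\mathcal{E}|\le3N-3$.
\end{prop}

\begin{proof}
If $N=1$, then $\mathcal{E}$ is empty. If $N\ge2$ and $\mathcal{E}\neq\emptyset$, apply Lemma \ref{towers}. The $B_j$ are proper free factors, and inherit the hypothesis. By induction, each $B_j$ carries at most $3\,\rk B_j-3$ members of $\mathcal{E}$. The claim follows by summing.
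\end{proof}

\begin{cor}\label{shrink}
Let $\eta_1,\dots,\eta_m$ be pairwise nonproportional ergodic currents. If
$$\inf_{\Phi\in\Out(F)}\|\Phi(\eta_1+\dots+\eta_m)\|=0,$$
then $m\le3N-3$.
\end{cor}

\begin{proof}
Let $B$ be a free factor carrying some $\eta_i$, and let $\eta_B$ be the sum of those it carries. The $B$-minimal subtrees of the trees $b\Phi$ have edges of length $1$, and have arbitrarily small pairing with $\eta_B$. So $B$ is not cyclic. Collapsing all orbits of edges but one in these subtrees shows that $\eta_B$ is thin.
\end{proof}

\subsection{Dual currents are thin}

\begin{prop}\label{thin}
Let $T\in\cvb(F)$ have trivial arc stabilizers. Let $\eta$ be a current dual to $T$, such that $\eta(\partial^2H)=0$ for every point stabilizer $H$. Then $\eta$ is thin.
\end{prop}

\begin{proof}
If $v(T)>0$, then Lemma \ref{volume} gives a Lipschitz map from $T$ to a one-edge free splitting $Z$, and $\pair Z\eta=0$. We now assume that $T$ has dense orbits.

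\medskip
\textit{Step 1: approximating $T$ by folding.} Some basis of $F$ contains an element that is hyperbolic in $T$. Choose a point $o$ on its axis that is fixed by no element of this basis. Let $S$ be the Cayley tree of the basis, metrized so that the map $f:S\to T$ sending the vertex $g$ to $go$ is isometric on edges. By the choice of $o$, every point of $S$ lies in an open interval on which $f$ is injective.

For such a morphism, Skora's deformation \cite[Section 3]{GL07} provides minimal $F$-trees $U_t$, for $t\in[0,\infty]$, and morphisms $\pi_t:S\to U_t$ and $f_t:U_t\to T$ with $f=f_t\pi_t$. The maps $\pi_0$ and $f_\infty$ are isometries, and the distance $d(\pi_t(s),\pi_t(s'))$ is continuous in $t$ for all $s,s'\in S$. The tree $U_t$ has trivial arc stabilizers because $T$ does.

By Lemma \ref{volume}, we have $v(U_t)=0$ if and only if $f_t$ is an isometry. This is a closed condition on $t$, so it first holds at some $t_0>0$. Take a sequence of parameters increasing strictly to $t_0$, and relabel the corresponding objects as $U_n,\pi_n,f_n$. Then $v_n:=v(U_n)$ is positive, and
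\begin{equation}\label{converge}
d(\pi_n(s),\pi_n(s'))\to d(f(s),f(s'))\qquad\text{for all }s,s'\in S.
\end{equation}
In particular $U_n\to T$, so $v_n\to0$ by upper semicontinuity. Note that $\pi_n$ is isometric on each edge $e$ of $S$, and that $f_n$ is isometric on $\pi_n(e)$.

Let $y_n$ be the midpoint of the arc of $U_n$ given by Lemma \ref{volume}, and let $Z_n$ be the associated splitting. Distinct points of $Fy_n$ are at least $v_n/(3N-3)$ apart. So a segment of length $2v_n$ contains at most $K:=6N-5$ of them.

Each $z\in Fy_n$ has trivial stabilizer, and therefore has finite preimage in $S$. Each end of a line $\ell$ of $S$ is thus eventually mapped to one of the two sides of $z$. We say that $\ell$ \emph{crosses} $z$ if these sides differ. The lines crossing $y_n$ form a compact open set. Its mass is $\pair{Z_n}{\eta}$, as one checks on counting currents. We will show that $\pair{Z_n}{\eta}\to0$.

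\medskip
\textit{Step 2: the map $Q$ has no atoms.} Let $X$ be the space of oriented lines of $S$ through the vertex $1$, i.e. of bi-infinite reduced words. The current $\eta$ induces a finite shift-invariant measure $\hat\eta$ on $X$. By Theorem \ref{KL}, almost every $\ell\in X$ lies in $L(T)$.

We claim that $A_x:=\{\ell\in X\cap L(T)\,|\,Q(\ell)=x\}$ is null for all $x\in T$. If $g_k$ is the $k$-th vertex of $\ell\in A_x$, then the $k$-th shift of $\ell$ is $g_k^{-1}\ell$. It lies in $A_x$ only if $g_k$ fixes $x$. By Poincar\'e recurrence, for almost every $\ell\in A_x$, this happens for infinitely many $k$ of each sign. Then $\ell\in\partial^2\mathrm{Stab}(x)$, and the claim follows from the hypothesis on $\eta$.

Let $D\subseteq T$ be the countable set of endpoints of the nonempty segments $f(e)\cap f(e')$, where $e$ and $e'$ are edges of $S$, possibly equal. By the claim, we have $Q(\ell)\notin D$ for almost every $\ell$.

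\medskip
\textit{Step 3: counting crossings.} Let $\ell\in L(T)$, and let $x:=Q(\ell)$. We first show that
\begin{equation}\label{near}
d(f_n(z),x)\le v_n\qquad\text{for all $z\in Fy_n$ crossed by }\ell.
\end{equation}
Let $g_k$ and $h_k$ be vertices of $\ell$ tending to its two ends. For $k$ large, we have $z\in[\pi_n(g_k),\pi_n(h_k)]$. By Lemma \ref{volume}, the point $f_n(z)$ lies within $v_n$ of $[g_ko,h_ko]$. If \eqref{near} fails, choose $x'\neq x$ in $[x,f_n(z)]$ with $d(x',f_n(z))>v_n$. The component of $\widehat T\smallsetminus\{x'\}$ containing $x$ is convex, and stays at distance more than $v_n$ from $f_n(z)$. It contains $g_ko$ and $h_ko$ for $k$ large, which is a contradiction.

For an edge path $I\subseteq\ell$ with $M$ edges, let $c_n(\ell,I)$ be the number of points of $Fy_n\cap\pi_n(I)$ crossed by $\ell$. By \eqref{near}, those lying in the image of a single edge are contained in a segment of length at most $2v_n$. Hence
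\begin{equation}\label{dominate}
c_n(\ell,I)\le KM\qquad\text{for all }n.
\end{equation}
We claim that if $x\notin D$, then
\begin{equation}\label{eventual}
c_n(\ell,I)\le K\qquad\text{for all sufficiently large }n.
\end{equation}

By \eqref{near}, the edges $e\subseteq I$ with $x\notin f(e)$ eventually contribute nothing. Let $e,e'\subseteq I$ be edges whose images contain $x$. Then $x$ is interior to $J:=f(e)\cap f(e')$. The subsegments of $\pi_n(e)$ and $\pi_n(e')$ lying over $J$ have the same length as $J$. By \eqref{converge}, the distances between their corresponding endpoints tend to $0$. Since $U_n$ is a tree, they eventually share the point lying over $x$.

For $n$ large, the images of all contributing edges therefore contain a common point $u_n$ with $f_n(u_n)=x$. Each point $z$ counted by $c_n(\ell,I)$ satisfies $d(z,u_n)=d(f_n(z),x)\le v_n$. All these points also lie on $[\pi_n(g_k),\pi_n(h_k)]$ for $k$ large. They are thus contained in a segment of length at most $2v_n$, which proves \eqref{eventual}.

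\medskip
\textit{Step 4: averaging.} Fix $M$. For $\ell\in X$, let $I(\ell)$ be the subpath with $M$ edges starting at the vertex $1$. If an oriented line crosses $y_n$, then $y_n$ lies in the image of one of its edges, and hence in the images of at least $M$ of its subpaths with $M$ edges. By $F$-invariance of $\eta$, we get
$$M\pair{Z_n}{\eta}\le\int_Xc_n(\ell,I(\ell))\,d\hat\eta(\ell).$$
By \eqref{dominate}, we may apply Fatou's lemma to the upper limit. Step 2 and \eqref{eventual} then give
$$\limsup_{n\to+\infty}\pair{Z_n}{\eta}\le\frac{K\,\hat\eta(X)}{M}.$$
As $M$ is arbitrary, the current $\eta$ is thin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-dual}]
Let $\mathcal{E}$ be a finite set of pairwise nonproportional ergodic currents that are dual to $T$, and are not carried by point stabilizers. Let $B$ be a free factor carrying one of them. Then $B$ is not elliptic. It is not cyclic either, since a hyperbolic element is not dual to $T$. Proposition \ref{thin}, applied to the $B$-minimal subtree, shows that the sum of the members carried by $B$ is thin. By Proposition \ref{hereditary}, we have $|\mathcal{E}|\le3N-3$. The last assertion of the theorem follows by ergodic decomposition, because almost every component of a dual current is dual.
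\end{proof}

\section{Growth under cocycles of automorphisms}\label{sec-growth}

\subsection{Cocycles with a moving basepoint}

Identifying a random subgroup with a fixed free group may destroy integrability. The following definition avoids this problem.

\begin{de}
Let $F$ be a free group of rank $N\ge1$. A \emph{based cocycle} over an ergodic system $(\Omega,\PP,\theta)$ is a pair of measurable maps $\phi:\Omega\to\Out(F)$ and $S:\Omega\to cv(F)$ such that, with
$$S_n(\omega):=S(\theta^n\omega)\Phi_n(\omega),$$
the functions $\log^+\Lip(S_0,S_1)$ and $\log^+\Lip(S_1,S_0)$ are integrable. The \emph{exponent} $\lambda(\omega,\eta)$ of a nonzero current is the limit of $\frac1n\log\pair{S_n(\omega)}{\eta}$, when it exists.
\end{de}

By \eqref{sym}, an integrable cocycle becomes a based cocycle when we set $S\equiv b$. We write $\lambda(\omega,g):=\lambda(\omega,\eta_g)$. The exponent of a finite sum of currents is the maximum of their exponents. By Kingman's theorem, the limits
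$$l:=\lim_{n\to+\infty}\frac1n\log\Lip(S_0,S_n),\qquad l':=\lim_{n\to+\infty}\frac1n\log\Lip(S_n,S_0)$$
exist and are constant almost everywhere. We call $l$ the \emph{drift}. By Poincar\'e recurrence, the trees $S(\theta^n\omega)$ return infinitely often to a compact subset of $cv(F)$. Comparing volumes at these times shows that $l,l'\ge0$, and that $l=0$ when $N=1$. By \eqref{lip}, we have
\begin{equation}\label{bounds}
-l'\le\liminf_{n\to+\infty}\frac1n\log\pair{S_n}{\eta}\le\limsup_{n\to+\infty}\frac1n\log\pair{S_n}{\eta}\le l
\end{equation}
for almost every $\omega$ and all $\eta\neq0$.

\begin{lemma}\label{zero}
If $l=0$, then almost surely every nonzero current has exponent $0$.
\end{lemma}

\begin{proof}
At the above return times, the trees $S_0$ and $S_n$ are uniformly bi-Lipschitz equivalent to $b$ and $b\Phi_n$ respectively. So \eqref{sym} gives $l'\le Cl=0$, and we conclude by \eqref{bounds}.
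\end{proof}

We will often pull a based cocycle back to an ergodic extension of $\Omega$. This does not change the trees $S_n$. A statement about these trees that holds almost surely on the extension also holds almost surely on $\Omega$. Indeed, the image of a conull Borel set is analytic, hence measurable and conull.

Assume that $\Out(F)$ acts on a standard Borel space. An \emph{invariant finite family} is a family of finite subsets $\mathcal{E}(\omega)$ of this space, with Borel graph, such that $\phi(\omega)\mathcal{E}(\omega)=\mathcal{E}(\theta\omega)$ almost surely. Its cardinality is almost surely constant. If this is nonzero, the graph carries the product of $\PP$ and the uniform measure on the fibres. This measure is preserved by $(\omega,e)\mapsto(\theta\omega,\phi(\omega)e)$. It has finitely many ergodic components, each of which is an extension of $\Omega$. A statement that holds almost surely on each component holds for almost every $\omega$ and \emph{all} $e\in\mathcal{E}(\omega)$.

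\begin{lemma}\label{finite}
Let $\mathcal{E}$ be an invariant finite family of projective currents. Almost surely, all its members have exponents, and the list of these exponents is deterministic. If $\mathcal{E}$ comes from an invariant finite family of conjugacy classes, then all these exponents are $0$.
\end{lemma}

\begin{proof}
The function $\log\big(\pair{S_1(\omega)}{\eta}/\pair{S_0(\omega)}{\eta}\big)$ is integrable on the graph of $\mathcal{E}$. Its $n$-th Birkhoff sum is $\log\big(\pair{S_n}{\eta}/\pair{S_0}{\eta}\big)$, so the first assertion is Birkhoff's theorem. For conjugacy classes, the number $\log\|g\|_{S_n(\omega)}$ is the value of the function $(\omega,[g])\mapsto\log\|g\|_{S(\omega)}$ at the $n$-th iterate of $(\omega,[g])$. By recurrence, it is bounded along a subsequence.
\end{proof}

\subsection{An equivariant tree}

The following construction is that of Karlsson and Ledrappier \cite{KaL06}. We keep the invariant measure, instead of choosing a section of it.

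\begin{prop}\label{tree}
Assume that $l>0$. After passing to an ergodic extension, there is a measurable map $\omega\mapsto[T(\omega)]\in\CVb(F)$ such that almost surely:
\begin{enumerate}
\item we have $[T(\theta\omega)\phi(\omega)]=[T(\omega)]$;
\item the tree $T(\omega)$ has dense orbits;
\item every current $\eta$ with $\pair{T(\omega)}{\eta}>0$ has exponent $l$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\Omega\times\CVb(F)$, we define
$$\Theta(\omega,[T]):=(\theta\omega,[T\phi(\omega)^{-1}]),\qquad\sigma(\omega,[T]):=\log\frac{\Lip(S_0(\omega),T)}{\Lip(S_1(\omega),T)}.$$
The function $\sigma$ is continuous in $[T]$, and $|\sigma|\le\log^+\Lip(S_0,S_1)+\log^+\Lip(S_1,S_0)$. So $\sigma$ belongs to the space $L^1(\Omega;C(\CVb(F)))$, which is stable under composition with $\Theta$. The $n$-th Birkhoff sum of $\sigma$ is $\log\Lip(S_0,T)-\log\Lip(S_n,T)$.

Let $\rho_n$ be the law of $(\omega,[S_n(\omega)])$, and let $\nu_n:=\frac1n\sum_{j=0}^{n-1}\Theta^j_*\rho_n$. Then $\nu_n$ has first marginal $\PP$, and
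$$\int\sigma\,d\nu_n=\frac1n\int\log\Lip(S_0,S_n)\,d\PP\ge l.$$
The probability measures with first marginal $\PP$ form a compact set for convergence against $L^1(\Omega;C(\CVb(F)))$, see \cite[Section 1.5]{Arn98}. Any cluster point $\nu$ of $(\nu_n)$ is $\Theta$-invariant, and satisfies $\int\sigma\,d\nu\ge l$. As $\PP$ is ergodic, almost every ergodic component of $\nu$ has first marginal $\PP$. We choose such a component on which $\sigma$ has integral at least $l$. This is our extension, and $[T]$ is the second coordinate. The first assertion is then clear.

By Birkhoff's theorem, almost surely
$$\lim_{n\to+\infty}\frac1n\log\Lip(S_n,T)\le-l.$$
We have $v(T)\le\vol(S_n)\Lip(S_n,T)$, and $\vol(S_n)$ is bounded along a subsequence. Hence $v(T)=0$, and $T$ has dense orbits. Finally, we have $\pair{S_n}{\eta}\ge\pair T\eta/\Lip(S_n,T)$ by \eqref{lip}. Together with \eqref{bounds}, this proves the last assertion.
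\end{proof}

\subsection{Chains of actions}

We recall some terminology from \cite[Section 5.4]{Hor16}. An \emph{$F$-chain of actions} is a finite rooted tree whose nodes are pairs $(H,T_H)$, where $H$ is a subgroup of $F$, equal to $F$ at the root. At a leaf, $T_H$ is a point. At any other node, $T_H\in\cvb(H)$ has dense orbits, and the groups of the children represent the $H$-conjugacy classes of its point stabilizers.

A tree with dense orbits is \emph{of surface type} if it is geometric, and all its indecomposable components are dual to minimal filling laminations on compact surfaces. The boundary curves of these surfaces are its \emph{special curves}. A chain is \emph{good} if every special curve of every tree $T_H$ of surface type is conjugate into a leaf.

\begin{theo}[Horbez {\cite[Theorem 5.23]{Hor16}}]\label{count}
The number of non-leaf nodes of a good $F_N$-chain of actions is at most $\frac{3N-2}{4}$.
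\end{theo}

The following observation lets us select special curves measurably.

\begin{lemma}\label{special}
Let $T,T'\in\cvb(F)$ be trees of surface type with the same point stabilizers. Then every special curve of $T$ is conjugate to a power of a special curve of $T'$.
\end{lemma}

\begin{proof}
The indecomposable components of $T'$ form a transverse covering \cite[Section 1]{Gui08}. Its skeleton is a simplicial $F$-tree, whose vertex groups are surface groups of $T'$ or point stabilizers of $T'$. Its edge groups are elliptic in $T'$, and every element that is elliptic in $T'$ is elliptic in the skeleton.

Let $\Sigma$ be one of the surfaces of $T$. An element of $\pi_1\Sigma$ is elliptic in $T$, or equivalently in $T'$, if and only if it is peripheral. So $\pi_1\Sigma$ acts on the skeleton with elliptic boundary subgroups, and no essential simple closed curve fixes an edge. By the transversality argument of \cite[Theorem III.2.6]{MS84}, it fixes a vertex. Since $\pi_1\Sigma$ is not elliptic in $T'$, it lies in the group of a surface $\Sigma'$ of $T'$. The boundary curves of $\Sigma$ are elliptic in $T'$, and are therefore peripheral in $\Sigma'$.
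\end{proof}

For $T\in\cvb(F)$ with dense orbits, consider all trees of surface type with the same point stabilizers as $T$. Let $\mathrm{Sp}(T)$ be the set of conjugacy classes of generators of the maximal cyclic subgroups containing a special curve of such a tree. This set is finite by Lemma \ref{special}, and is equivariant. It only depends on the system of point stabilizers of $T$. This system is a Borel function of $T$ with countably many values, as it consists of the maximal finitely generated subgroups on which $\|\cdot\|_T$ vanishes. Hence $\mathrm{Sp}$ is Borel.

\begin{prop}\label{induction}
Let $(\phi,S)$ be a based cocycle on $F$. For almost every $\omega$, there exist an $F$-chain of actions, numbers $l_H\ge0$ attached to its nodes, and a finite set $\mathcal{D}$ of ergodic currents, with the following properties.
\begin{enumerate}
\item We have $l_H=0$ if and only if $H$ is a leaf. Every nonzero current $\eta$ carried by $H$ satisfies $\limsup\frac1n\log\pair{S_n(\omega)}{\eta}\le l_H$.
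\item A nonzero current $\eta$ carried by $H$ has exponent $l_H$ if $H$ is a leaf, or if $\pair{T_H}{\eta}>0$.
\item The members of $\mathcal{D}$ have exponents. If $H$ is not a leaf, then every current on $H$ dual to $T_H$ is a sum of multiples of members of $\mathcal{D}$ and of currents carried by children of $H$.
\item All special curves of the chain have exponent $0$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on the rank. If $l=0$, which includes the case of rank one, then the chain with a single node works by Lemma \ref{zero}. Assume that $l>0$, and pass to the extension given by Proposition \ref{tree}. We take $(F,T(\omega))$ as the root, with $l_F:=l$. Properties 1 and 2 hold at the root, by \eqref{bounds} and Proposition \ref{tree}.

Let $\mathcal{D}_0(\omega)$ be the set of projective ergodic currents that are dual to $T(\omega)$, and are not carried by a point stabilizer. It is finite by Theorem \ref{intro-dual}. Its graph is Borel, since ergodic currents form a Borel set and there are countably many finitely generated subgroups. So $\mathcal{D}_0$ is an invariant finite family. By Lemma \ref{finite} and Theorem \ref{intro-dual}, Property 3 holds at the root for any $\mathcal{D}$ containing representatives of $\mathcal{D}_0(\omega)$. Lemma \ref{finite}, applied to $\mathrm{Sp}(T(\omega))$, gives Property 4 at the root.

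The conjugacy classes of nontrivial point stabilizers of $T(\omega)$ also form an invariant finite family. Let $\Omega'$ be an ergodic component of its graph. On $\Omega'$, the rank of the stabilizer is a constant $r<N$. In each conjugacy class of subgroups of rank $r$, fix once and for all a representative $H$, and an isomorphism $j_H:F_r\to H$.

Let $(\omega,[H])\in\Omega'$, and write $[H']=\phi(\omega)[H]$. Choose an automorphism $\alpha$ representing $\phi(\omega)$ such that $\alpha(H)=H'$. As $H'$ is malnormal, the outer class $\phi'(\omega,[H])$ of $j_{H'}^{-1}\alpha j_H$ does not depend on the choice of $\alpha$. Let $S'(\omega,[H])\in cv(F_r)$ be the $H$-minimal subtree of $S(\omega)$, viewed as an $F_r$-tree through $j_H$. Then $S'_n(\omega,[H])$ is the $H$-minimal subtree of $S_n(\omega)$. The function $\Lip$ does not increase when we restrict to a subgroup. So $(\phi',S')$ is a based cocycle over $\Omega'$. Moreover, a current on $H$ has the same pairing with $S'_n$ as the corresponding current on $F$ has with $S_n$.

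We apply the induction hypothesis on each of the finitely many components $\Omega'$. For almost every $\omega$, this gives a chain and a finite set of currents for every nontrivial point stabilizer of $T(\omega)$. We attach these chains to the root, together with a leaf for the trivial group. We let $\mathcal{D}$ be the union of these finite sets and of representatives of $\mathcal{D}_0(\omega)$.
\end{proof}

\subsection{The Oseledets filtrations}

We apply Proposition \ref{induction} with $S\equiv b$, and fix $\omega$ for which its conclusion holds. By Properties 2 and 3, and induction from the leaves, every nonzero current has an exponent. Each nontrivial node $H$ contains an element of exponent $l_H$: any hyperbolic element will do, or any nontrivial element if $H$ is a leaf. By Property 1, the numbers $l_H$ are therefore nonincreasing along the chain.

\begin{proof}[Proof of Theorem \ref{intro-classes}]
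Follow an element $g\neq1$ down the chain for as long as it is elliptic. We reach a node $H$ that is a leaf, or at which $g$ is hyperbolic, and then $\lambda(\omega,g)=l_H$. So the positive exponents of conjugacy classes are exactly the numbers $l_H$ attached to non-leaf nodes. By Property 4, a special curve is elliptic at every non-leaf node containing it, so the chain is good. By Theorem \ref{count}, there are at most $\frac{3N-2}{4}$ positive exponents. Since
\begin{equation}\label{equiv}
\lambda(\theta\omega,\phi(\omega)g)=\lambda(\omega,g),
\end{equation}
the set of positive exponents is a $\theta$-invariant measurable function of $\omega$. It is thus almost surely equal to a constant set $\{\lambda_1>\dots>\lambda_p\}$. We set $\lambda_{p+1}:=0$.

Call a nontrivial subgroup \emph{$i$-slow} if all its nontrivial elements have exponent at most $\lambda_i$. Let $\HH_i(\omega)$ be the set of conjugacy classes of maximal $i$-slow subgroups. We claim that these are represented by the nontrivial nodes $H$ with $l_H\le\lambda_i$ that have no proper ancestor with this property.

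These nodes are $i$-slow. None of them descends from another, so they form a subgroup system. Conversely, let $A$ be an $i$-slow subgroup contained in a node $H$ with $l_H>\lambda_i$. All elements of $A$ are elliptic in $T_H$. As arc stabilizers are trivial, each nontrivial element of $A$ has a unique fixed point. Two elements with distinct fixed points would have a hyperbolic product. So $A$ fixes a point, and is conjugate into a child of $H$. Repeating this argument proves the claim.

Hence $\HH_i(\omega)$ is a subgroup system. It is defined by countably many conditions on the measurable functions $\lambda(\cdot,g)$, so it is measurable. It is equivariant by \eqref{equiv}, and the systems are clearly nested. Finally, an element $g\neq1$ is conjugate into a member of $\HH_i(\omega)$ if and only if $\lambda(\omega,g)\le\lambda_i$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-currents}]
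By Property 1 and the above description of $\HH_i(\omega)$, all currents carried by $\HH_i(\omega)$ have exponent at most $\lambda_i$. Let $\eta$ be an ergodic current that is not proportional to a member of $\mathcal{D}$. Following it down the chain, we find a node $H$ carrying $\eta$ with $\lambda(\omega,\eta)=l_H$. Write $l_H=\lambda_i$. Then $\eta$ is carried by $\HH_i(\omega)$ and not by $\HH_{i+1}(\omega)$, so it is not exceptional. Up to scaling, all exceptional currents therefore lie in the finite set $\mathcal{D}$.

The definition of exceptional currents does not involve the chain, and is Borel and equivariant. So their projective classes form an invariant finite family. By Lemma \ref{finite}, their exponents are deterministic. Let $\Lambda$ consist of these exponents and of the $\lambda_i$. By Properties 2 and 3, the exponent of any nonzero current is a maximum of numbers $l_H$ and of exponents of members of $\mathcal{D}$. It thus belongs to $\Lambda$.

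If $\eta$ is the sum of representatives of the exceptional currents with negative exponent, then $\|\Phi_n(\omega)\eta\|\to0$. By Corollary \ref{shrink}, there are at most $3N-3$ of them. For those with positive exponent, we pass to the natural extension of $\Omega$, so that $\theta$ becomes invertible. We then apply Birkhoff's theorem in negative time to the function used in Lemma \ref{finite}. For every exceptional current $\eta$, we get
$$\lim_{n\to+\infty}\frac1n\log\|\Phi_n(\theta^{-n}\omega)^{-1}\eta\|=-\lambda(\omega,\eta).$$
So Corollary \ref{shrink} applies again. Altogether, we have $|\Lambda|\le p+1+2(3N-3)<7N$.

It remains to prove the third assertion. The generators listed there belong to $\mathcal{C}_t(\omega)$. Conversely, let $\eta\in\mathcal{C}_t(\omega)$ be nonzero, and carried by a node $H$ with $l_H>t$. By Property 2, the node $H$ is not a leaf, and $\eta$ is dual to $T_H$. We decompose $\eta$ using Property 3, and note that each summand lies in $\mathcal{C}_t(\omega)$. Starting at the root and iterating, we write any element of $\mathcal{C}_t(\omega)$ as a sum of currents carried by nodes with $l_H\le t$, and of multiples of members of $\mathcal{D}$ with exponent at most $t$. Such a member is either exceptional, or carried by some $\HH_i(\omega)$ with $\lambda_i\le t$. This gives the announced generators. It also shows that $\mathcal{C}_t(\omega)$ is a finite sum of closed cones. As $\|\cdot\|$ is linear and proper on $\Curr(F_N)$, such a sum is closed.
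\end{proof}

\subsection{Some consequences}

We first check that Theorem \ref{intro-classes} contains the filtration of \cite[Theorem 0.3]{Hor16}.

\begin{cor}\label{iid}
If the increments are independent with law $\mu$, then the systems $\HH_i$ are deterministic, and invariant under the support of $\mu$.
\end{cor}

\begin{proof}
We may take for $\Omega$ the space of sequences of increments. By equivariance and independence, the law $\nu$ of $\HH_i$ satisfies $\nu(x)=\sum_\phi\mu(\phi)\nu(\phi x)$. The finite set on which $\nu$ is maximal is therefore invariant under the support of $\mu$. Removing this set and iterating, we see that $\nu$ is invariant. The conditional law of $\HH_i$ given the first $n$ increments is then $\nu(\Phi_n\,\cdot)=\nu$. So $\HH_i$ is independent of all the increments. Being a function of them, it is almost surely constant.
\end{proof}

For automorphisms, and for the word length $|\cdot|$, the filtration is a flag of subgroups.

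\begin{cor}
Let $\alpha:\Omega\to\Aut(F_N)$ be a measurable map such that $\log\max_a|\alpha(\omega)a|$ is integrable, where $a$ runs over the basis. Let $A_n$ be the associated cocycle. There exist (deterministic) numbers $\kappa_1>\dots>\kappa_q>\kappa_{q+1}=0$, with $q\le\frac{3N+1}{4}$, and finitely generated subgroups
$$F_N=K_1(\omega)\supsetneq\dots\supsetneq K_{q+1}(\omega)$$
satisfying $\alpha(\omega)K_i(\omega)=K_i(\theta\omega)$, with the following property. Almost surely, for all $g\neq1$, the sequence $\frac1n\log|A_n(\omega)g|$ converges to $\kappa_i$, where $i$ is the largest index such that $g\in K_i(\omega)$.
\end{cor}

\begin{proof}
Extend $\alpha$ to $F_N\ast\langle s\rangle$ by fixing $s$, and apply Theorem \ref{intro-classes}. We have $\|A_n(gs)\|=|A_ng|+1$. So the limits exist, and form an invariant, hence deterministic, set with at most $\frac{3N+1}{4}$ positive elements. The elements with rate at most $\kappa_i$ form a subgroup $K_i$, by the triangle inequality. All conjugacy classes in $K_i\ast\langle s\rangle$ have exponent at most $\kappa_i$. This group therefore lies in a member $H$ of the subgroup system associated to the exponent $\kappa_i$. If $g\in H\cap F_N$, then $gs\in H$, so $g\in K_i$. Hence $K_i=H\cap F_N$, which is finitely generated by Howson's theorem.
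\end{proof}

The theorem of Karlsson and Ledrappier provides one horofunction with a linear rate along the orbit. Karlsson has suggested that, in many spaces, every horofunction should have such a rate \cite{Kar22}. We obtain this for the backward Lipschitz metric on outer space.

\begin{cor}
For almost every $\omega$, and every function $\xi$ in the backward horocompactification of outer space, the sequence $\frac1n\xi(b\Phi_n(\omega))$ converges to an element of $\Lambda$.
\end{cor}

\begin{proof}
By \cite[Proposition 4.5]{Hor16}, there are nonzero currents $\eta_1,\dots,\eta_k$ such that $\xi(x)$ differs by a constant from $\log\max_j\pair{x}{\eta_j}$, for all $x$ of covolume one. We conclude by Theorem \ref{intro-currents}.
\end{proof}

Our arguments do not determine the signs of the exceptional exponents.

\begin{question}\label{sign}
Is the exponent of an exceptional current always nonpositive? If so, the negative elements of $\Lambda$ would be opposites of exponents of conjugacy classes for the time-reversed cocycle, and $\Lambda$ would have at most $2\lfloor\frac{3N-2}{4}\rfloor+1$ elements.
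\end{question}

\end{document}
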